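# Tilting bundles from chip-firing, and non-commutative crepant resolutions of quiver and toric singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every framed quiver moduli space has a tilting bundle, for an arbitrary quiver and an arbitrary dimension vector. The same argument proves Van den Bergh's conjecture on the existence of non-commutative crepant resolutions (NCCRs) for all Gorenstein toric rings whose weights lie on the rays of a root system of type A. These include all Gorenstein affine toric quiver varieties and all Gorenstein Hibi rings with planar Hasse graph. A variant proves the conjecture for all toric fourfolds with class group of rank two. We also exhibit a Gorenstein Hibi ring that has an NCCR, but none given by divisorial ideals.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic zero. An *NCCR* of a normal Gorenstein domain $R$ is an algebra $\operatorname{End}_R(M)$, with $M\neq0$ finitely generated and reflexive, that has finite global dimension and is a maximal Cohen–Macaulay $R$-module [V1]. It is *splitting* if $M$ is a direct sum of divisorial ideals.

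Van den Bergh conjectured that every Gorenstein toric ring has an NCCR [V2, Conjecture 3.7]. Constructing NCCRs is a main motivation for describing the weights and conic divisorial ideals of Hibi rings and their generalizations [HiN, Ma].

### Previous results

The conjecture is open; see [HaN] for a recent account. The main known cases are:

- dimension three [Br];
- class group of rank one [V1, To, MS];
- quasi-symmetric weights, meaning that the weights on each line through the origin sum to zero [SV1];
- rings with a crepant GIT resolution whose fibres have dimension at most one [SV2];
- Segre products of polynomial rings [HiN], Hibi rings with class group of rank two [Na], and section rings of certain vector bundles, for example over products of projective spaces [HaN].

Apart from [SV2], these cases have splitting NCCRs. Some toric rings have no splitting NCCR [SV1, §10.1]. The construction in [SV2] gets around this, but it needs all groups $\operatorname{Ext}^{\geq2}$ between vector bundles to vanish.

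For framed quiver moduli, tilting bundles were known for Grassmannians [Ka], acyclic quivers [Cr], symmetric quivers [HLS], and the non-commutative Hilbert schemes of free algebras [LSV].

### New results

Let $Q$ be a finite quiver with vertices $0,\dots,r$. Loops and oriented cycles are allowed. Let $V_i$ be a vector space of dimension $\alpha_i\geq1$, with $\alpha_0=1$, and put
$$W=\bigoplus_{a:j\to i}\operatorname{Hom}(V_j,V_i),\qquad G=\prod_{i=1}^r GL(V_i).$$
Let $X(Q,\alpha)$ be the moduli space of representations generated by $V_0$. These smooth varieties include all framed quiver moduli, or non-commutative Hilbert schemes, of [ER] with trivial stability on the unframed quiver.

**Theorem A.** *Every nonempty $X(Q,\alpha)$ has a tilting bundle $T$. Suppose in addition that $Q$ has a simple representation of dimension $\alpha$, and that*
$$\sum_{a:j\to i}\alpha_j=\sum_{a:i\to j}\alpha_j\quad\text{for all } i.$$
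*Then $\Bbbk[W]^G$ is Gorenstein and $\operatorname{End}(T)$ is an NCCR of it.*

By a *toric ring* we mean the ring of a pointed normal affine semigroup. Its *weights* are the classes in $\operatorname{Cl}(R)$ of the torus-invariant prime divisors.

**Theorem B.** *Let $R$ be a Gorenstein toric ring. Suppose $\operatorname{Cl}(R)_{\mathbb Q}$ has a basis $\epsilon_1,\dots,\epsilon_r$ such that, with $\epsilon_0=0$, every weight either is a positive multiple of some $\epsilon_i-\epsilon_j$ or has all coordinates $\leq0$. Then $R$ has an NCCR.*

**Theorem C.** *Let $R$ be a Gorenstein toric ring with class group of rank two. Suppose some open half-plane bounded by a line through the origin contains at most two of the rays spanned by the weights. Then $R$ has an NCCR. The hypothesis holds whenever the weights span at most six rays, and in particular whenever $\dim R=4$.*

In all three theorems the NCCR is derived equivalent to a crepant resolution by a variety or a Deligne–Mumford stack. There is no symmetry hypothesis and no bound on the dimension of the fibres.

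**Corollary D.** *The following have NCCRs:*

1. *all Gorenstein affine toric quiver varieties;*
2. *all Gorenstein Hibi rings $\Bbbk[\Pi]$ such that the Hasse diagram of $\widehat\Pi=\Pi\cup\{\hat0,\hat1\}$ is planar as an undirected graph;*
3. *all Gorenstein Hibi rings with class group of rank at most three.*

Part (2) also holds for the rings of balanced signed posets in [Ma], when the associated type A Hasse diagram is planar. The next result shows that conic ideals alone cannot prove even part (3).

**Proposition E.** *There is a Gorenstein Hibi ring with class group $\mathbb Z^3$ that has no splitting NCCR.*

We do not prove Van den Bergh's conjecture in general, nor for all Hibi rings.

### Method

We start from tautological bundles indexed by parking functions. They generate the derived category, but they can have extensions in arbitrarily high degree. We order them using a version of Dhar's burning algorithm [Dh, PS]. In this order, each bundle has no higher self-extensions modulo the earlier ones, so the extensions can be removed one bundle at a time.

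The removal step follows the ideas of universal extensions [HP] and silting reduction [AI]. We also use the filtration of local cohomology familiar from [HL], and the complexes supported on unstable strata from [SV1].

## 2. A criterion for tilting bundles

Let $G$ be a reductive group, $W$ a representation, $A=\Bbbk[W]$ and $R=A^G$. Let $\theta$ be a character whose semistable locus $W^{ss}$ is nonempty and has finite stabilizers. Put
$$Z=W\setminus W^{ss},\qquad X=[W^{ss}/G].$$
Then $X$ is a smooth Deligne–Mumford stack, with coarse space projective over $\operatorname{Spec}R$.

We write $\operatorname{thick}$ and $\operatorname{Loc}$ for the thick and localizing subcategories generated by a family of objects. A *tilting bundle* is a vector bundle $T$ with $\operatorname{Ext}^{>0}(T,T)=0$ and $\operatorname{thick}T=D^b(X)$.

For an irreducible representation $\chi$, put $A(\chi)=A\otimes\chi$ and $\mathcal O(\chi)=A(\chi)|_X$. For a set $S$ of irreducibles, $A(S)$ and $\mathcal O(S)$ denote the corresponding families, or their direct sums when $S$ is finite.

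For $N$ in the unbounded derived category of equivariant $A$-modules, put
$$N\langle\chi\rangle=\operatorname{Hom}_G(\chi,N)=\operatorname{RHom}(A(\chi),N).$$
We say that $N$ *vanishes on* $S$ if $N\langle\chi\rangle$ is acyclic for all $\chi\in S$. Such objects form a localizing subcategory $\mathcal V_S$.

Write $\Gamma_Y$ for derived local cohomology along a closed invariant subset $Y$. There is a triangle
$$(\Gamma_ZN)\langle\chi\rangle\to N\langle\chi\rangle\to\operatorname{RHom}_X(\mathcal O(\chi),N|_X).\tag{1}$$

**Lemma 2.1.** *Let $S'\subseteq S$ be finite, and let $\mathcal K\subseteq\operatorname{thick}A(S')$ consist of objects supported on $Y$. If $N$ vanishes on $S'$ and $\Gamma_YN\in\operatorname{Loc}(\mathcal K\cup\mathcal V_S)$, then $\Gamma_YN$ vanishes on $S$.*

*Proof.* For $K\in\mathcal K$ we have $\operatorname{RHom}(K,\Gamma_YN)=\operatorname{RHom}(K,N)=0$.

Consider the functor $\Phi=\operatorname{RHom}(A(S),-)$ to the derived category of $\operatorname{End}A(S)$. It preserves direct sums and has kernel $\mathcal V_S$. It induces isomorphisms on morphisms out of $\operatorname{thick}A(S)$. Thus $\Phi\Gamma_YN$ lies in $\operatorname{Loc}(\Phi\mathcal K)$ and is right orthogonal to $\Phi\mathcal K$. Hence it is zero. ∎

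Call a set $C$ of irreducibles *ample* if, for each irreducible $\nu$, we have $\nu\otimes\theta^n\in C$ for all $n\gg0$. In this case
$$\operatorname{thick}\mathcal O(C)=D^b(X).\tag{2}$$
Indeed, the bundles $\mathcal O(\nu)$ generate. The Koszul complex on sections of $\mathcal O(\theta^n)$ with no common zero resolves $\mathcal O(\nu)$ by sums of bundles $\mathcal O(\nu\otimes\theta^{jn})$ with $j\geq1$.

**Theorem 2.2.** *Let $C$ be ample. Let $\mathcal B_1,\dots,\mathcal B_m$ be finite subsets of $C$ whose bundles together generate $D^b(X)$. Suppose that for each $t$ there is a finite set $S_t$, with $\mathcal B_{<t}\subseteq S_t\subseteq C$, such that:*

*(i) $\mathcal O(S_t)\in\operatorname{thick}\mathcal O(\mathcal B_{<t})$;*

*(ii) if $N\in\operatorname{Loc}A(C)$ vanishes on $S_t$, then $\Gamma_ZN$ vanishes on $\mathcal B_{\leq t}$.*

*Then $X$ has a tilting bundle.*

*Proof.* Let $\mathcal U\subseteq D^b(X)$ be the extension closure of the objects $\mathcal O(\chi)[j]$ with $\chi\in C$ and $j\geq0$. Starting from $T_0=0$, we construct $T_t\in\mathcal U$ with
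$$\operatorname{thick}T_t=\operatorname{thick}\mathcal O(\mathcal B_{\leq t}),\qquad \operatorname{Ext}^{>0}(T_t,\mathcal O(\chi))=0\quad(\chi\in C).\tag{3}$$

Such an object satisfies $\operatorname{Ext}^{>0}(T_t,T_t)=0$, because it lies in $\mathcal U$. It is also a vector bundle. To see this, suppose $\mathcal H^j(T_t^\vee)\neq0$ for some $j>0$. Serre vanishing on the coarse space gives $\chi=\nu\otimes\theta^n\in C$ with $H^j(X,T_t^\vee\otimes\mathcal O(\chi))\neq0$, contradicting (3). So the perfect complexes $T_t$ and $T_t^\vee$ both lie in degrees $\leq0$, and $T_t$ is a bundle. In particular $T_m$ will be a tilting bundle.

*Construction.* Put $T=T_{t-1}$ and start with $E=\mathcal O(\mathcal B_t)$. Suppose $n\geq1$ is maximal with $\operatorname{Ext}^n(E,T)\neq0$. Generators of this finite $R$-module give a map $E\to T^{\oplus a}[n]$. Replace $E$ by its fibre. This is an extension of $E$ by $T^{\oplus a}[n-1]$, and it has $\operatorname{Ext}^{\geq n}(-,T)=0$.

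After finitely many steps we obtain $E\in\mathcal U$ with $\operatorname{Ext}^{>0}(E,T)=0$, and a map $E\to\mathcal O(\mathcal B_t)$ with fibre in $\operatorname{thick}T$. Put $T_t=T\oplus E$. It remains to prove that $\operatorname{Ext}^{>0}(E,\mathcal O(\chi))=0$ for $\chi\in C$.

*Vanishing.* Choose a free resolution of $\operatorname{Hom}(A(S_t),A(\chi))$ over $\operatorname{End}A(S_t)$. It gives a triangle
$$F\to A(\chi)\to N,$$
where $F$ is a complex of sums of copies of $A(S_t)$ in degrees $\leq0$. The object $N$ lies in $\operatorname{Loc}A(C)$, is concentrated in degrees $\leq0$, and vanishes on $S_t$. By (ii) and (1),
$$\operatorname{RHom}_X(T,N|_X)=0,\qquad \operatorname{RHom}_X(E,N|_X)\cong\bigoplus_{\psi\in\mathcal B_t}N\langle\psi\rangle.$$
Hence $\operatorname{Ext}^{>0}(E,N|_X)=0$.

By (i), $F|_X$ lies in $\operatorname{Loc}T\simeq D(\operatorname{End}T)$. It corresponds to $\operatorname{RHom}(T,F|_X)=\operatorname{RHom}(T,\mathcal O(\chi))$, which is a module in degree zero. So $F|_X$ is a homotopy colimit of bounded complexes of sums of copies of $T$ in degrees $\leq0$. Since $E$ is compact and $\operatorname{Ext}^{>0}(E,T)=0$, we get $\operatorname{Ext}^{>0}(E,F|_X)=0$. The triangle now gives (3). ∎

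The passage to NCCRs is standard; compare [SV2].

**Lemma 2.3.** *Suppose that $\det W$ is trivial, and that $\pi:X\to\operatorname{Spec}R$ is an isomorphism outside a subset of codimension at least two in $\operatorname{Spec}R$. If $T$ is a tilting bundle on $X$, then $R$ is Gorenstein and $\Lambda=\operatorname{End}T$ is an NCCR.*

*Proof.* We have $\omega_X\cong\mathcal O_X$. For perfect $E$, Grothendieck duality (see [Ni] for stacks) gives
$$\operatorname{RHom}_R(R\pi_*E,\omega_R)\cong R\pi_*(E^\vee).\tag{4}$$
Taking $E=\mathcal End\,T$ shows that $\Lambda$ is maximal Cohen–Macaulay. Since $\mathcal O_X$ is a summand of $\mathcal End\,T$, we have $R\pi_*\mathcal O_X=R$, and (4) gives $\omega_R\cong R$.

The map $\Lambda\to\operatorname{End}_R((\pi_*T)^{**})$ is an isomorphism in codimension one between reflexive modules, so it is an isomorphism. Finally, $\Lambda$ has finite global dimension because it is derived equivalent to the smooth stack $X$; see [HV, Theorem 7.6] and its use in [SV2]. ∎

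For a toric ring we use the Cox presentation $R=\Bbbk[W]^G$. Here $G$ is diagonalizable with character group $\operatorname{Cl}(R)$, and the weights of $W$ are the weights of $R$. They positively span $\operatorname{Cl}(R)_{\mathbb Q}$. The codimension hypothesis of Lemma 2.3 holds, and $R$ is Gorenstein exactly when $\det W$ is trivial [SV1, SV2].

## 3. Burning words

Fix nonnegative integers $m_{ji}$ for $0\leq j\leq r$ and $1\leq i\leq r$. For $b\in\mathbb N^r$, put $b_0=1$ and
$$d_i(b)=\sum_{j=0}^r m_{ji}b_j.$$

A *configuration* is a tuple $p=(p_1,\dots,p_r)$ of finite subsets of $\mathbb Z$. We regard each element of $p_i$ as a pile of chips at vertex $i$. The *type* of $p$ is $(\#p_i)_i$, and $|p|$ is the sum of all its piles. We write $p\geq0$ if all piles are nonnegative. For configurations of the same type, $q\geq p$ means that the sorted lists at each vertex compare entry by entry.

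For $p\geq0$, run the following algorithm, starting from $s=b=0\in\mathbb N^r$.

> While there is an $i$ with $s_i<d_i(b)$, take the least such $i$. If $s_i\in p_i$, write the letter $1$, call that pile *burnt*, and increase $b_i$ by one. Otherwise write $0$. In both cases, then increase $s_i$ by one.

At all times $b_i=\#(p_i\cap[0,s_i))$ and $s\leq d(b)$. So the algorithm stops, with $s=d(b)$. Let $w(p)$ be the word written. Call $p$ *parking* if all its piles burn.

The state $(s,b)$ is determined by the letters written so far. In particular, no word $w(p)$ is a proper prefix of another. We order words lexicographically with $0<1$, and we order pairs (integer, word) lexicographically.

**Lemma 3.1.** *If $p\geq0$, $p'\subseteq p$ and $q\geq p'$, then $w(q)\leq w(p)$.*

*Proof.* Suppose the two runs have agreed so far, and the run for $q$ now writes $1$ at vertex $i$. Then
$$\#(p_i\cap[0,s_i])\geq\#(q_i\cap[0,s_i])=b_i+1.$$
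So $s_i\in p_i$, and the run for $p$ also writes $1$. ∎

Now let $p'\geq0$ have type $b$, and let $p''$ be a configuration with $p_i''\subseteq[d_i(b),\infty)$ for all $i$. A *move* does the following for each pile of each $p''_i$:

- it transfers at most $m_{ji}$ chips to each pile of $p'_j$, for every $j\geq1$;
- it discards at most $m_{0i}$ chips.

The empty move is allowed. If afterwards the piles at each vertex have distinct sizes, they form a configuration $q$, called the *result* of the move.

**Lemma 3.2.** *Every result $q$ satisfies $q\geq0$ and*
$$(|q|,w(q))\leq(|p'|+|p''|,\,w(p')).$$
*The inequality is strict if $p'$ is parking and the move is nonempty.*

*Proof.* A pile of $p_i''$ loses at most $d_i(b)$ chips, so $q\geq0$. If any chip is discarded, the first coordinate drops. Assume that none is discarded.

Call a pile of $p'$ *untouched* if it receives no chips, and let $g_j$ be the number of untouched piles at vertex $j$. A pile of $p''_i$ loses at most $\sum_{j\geq1}m_{ji}(b_j-g_j)$ chips. It therefore retains at least $d_i(g)$.

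Run the algorithm on $q$ and on $p'$ together. We show by induction that, as long as the words agree, the two runs burn the same piles, all untouched.

Suppose this holds so far, and the run for $q$ now writes $1$ at vertex $i$. Only untouched piles have burnt, so $s_i<d_i(g)$. Hence the pile now burning comes from $p_i'$. It has not yet burnt in the run for $p'$, so its original size is at least $s_i$. Its new size is $s_i$. Thus it is untouched, and it burns in both runs.

It follows that at the first disagreement the run for $q$ writes $0$. If $p'$ is parking and the move is nonempty, the run for $p'$ eventually burns a pile that is not untouched. So a disagreement occurs. ∎

## 4. Proof of Theorems A and B

### 4.1. Two settings

We treat the following settings together.

**(Q)** The data $G,W,\alpha$ are as in Theorem A, and $m_{ji}$ is the number of arrows $j\to i$. Take $\theta=\bigotimes_{i\geq1}\det V_i$. The semistable representations are those generated by $V_0$, and $G$ acts freely on them [ER]. To an irreducible $\chi$ with highest weights $\chi_{i,1}\geq\dots\geq\chi_{i,\alpha_i}$ we attach the configuration
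$$p_i(\chi)=\{\chi_{i,a}+\alpha_i-a:1\leq a\leq\alpha_i\}.$$

**(T)** The data $G,W$ are the Cox presentation of a ring as in Theorem B. Rescale the basis by a common factor so that every character $\chi$ has integer coordinates $\chi_i$. A weight $m(\epsilon_i-\epsilon_j)$, with $m>0$, $i\geq1$ and $j\neq i$, is called an *arrow* $j\to i$ of size $m$. All other weights have nonpositive coordinates. Let $m_{ji}$ be the total size of the arrows $j\to i$. Put $\alpha_i=1$ and $p_i(\chi)=\{\chi_i\}$. Take any $\theta$ with positive coordinates.

In (T), a point is semistable exactly when every vertex can be reached from $0$ along arrows whose coordinates are nonzero at that point. Indeed, suppose the set $U$ of unreachable vertices is nonempty. Then the form $\sum_{i\in U}\chi_i$ is nonpositive on the weights in the support of the point, and positive on $\theta$. If $U$ is empty, a spanning tree directed away from $0$ gives a basis of weights whose open cone contains $\theta$. This also shows that stabilizers are finite. Semistable points exist because the weights positively span.

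In both settings put
$$C=\{\chi:p(\chi)\geq0\},\qquad \kappa(\chi)=\big(|p(\chi)|,\,w(p(\chi))\big).$$
The set $C$ is ample. We call $\kappa(\chi)$ the *key* of $\chi$. Only finitely many elements of $C$ have key below any given bound. Call $\chi$ *parking* if $p(\chi)$ is parking. This depends only on the key, and there are finitely many parking $\chi$.

### 4.2. Unstable strata

Fix $b\in\mathbb N^r$ with $b\leq\alpha$ and $b\neq\alpha$.

In (Q), choose $V_i=V_i'\oplus V_i''$ with $\dim V_i'=b_i$, and put $V_0'=V_0$. Let $P$ be the stabilizer of the subspaces $V_i'$, and let $H=\prod GL(V_i')\times GL(V_i'')$ be its Levi subgroup. The nilradical of $\mathfrak p$ is $\mathfrak n=\bigoplus\operatorname{Hom}(V_i'',V_i')$. Let $L\subseteq W$ consist of the representations that preserve $V'$. Let $L^\circ\subseteq L$ be the open set where $V_0$ generates $V'$.

In (T), call a vertex $i$ *primed* if $b_i=1$, and *double-primed* otherwise. Put $P=H=G$ and $\mathfrak n=0$. Let $L$ be the subspace where all arrows from primed to double-primed vertices vanish. Let $L^\circ\subseteq L$ be the open set where every primed vertex is reachable.

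The unstable locus $Z$ is the disjoint union of the smooth locally closed sets
$$Z_b=G\cdot L^\circ\cong G\times^PL^\circ,$$
some of which may be empty. In (Q), the inverse of the isomorphism sends a representation to its subrepresentation generated by $V_0$. The union of the $Z_b$ with $\sum b_i$ at most a given number is closed.

An irreducible representation $\mu$ of $H$ gives configurations $p'(\mu)$ and $p''(\mu)$, of types $b$ and $\alpha-b$. In (Q), with highest weights $\mu'$ on $V'$ and $\mu''$ on $V''$, they are
$$p_i'=\{\mu'_{i,a}+b_i-a\}_a,\qquad p_i''=\{\mu''_{i,a}+\alpha_i-a\}_a.$$
In (T), they are the primed and double-primed coordinates of $\mu$. Call $\mu$ *heavy* if
$$p_i''(\mu)\subseteq[d_i(b),\infty)\quad\text{for all }i.$$
In (Q) this says that all $\mu''_{i,a}\geq d_i(b)-b_i$.

As an $H$-module, write $L=L'\oplus L''\oplus L^-$. Here $L'$ consists of the maps between primed spaces with target different from $0$, and $L''$ consists of the maps between double-primed spaces. The summand $L^-$ is the rest. The following facts about irreducible constituents are immediate, using Pieri's rule in (Q).

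- **(F1)** Tensoring with $(L'\oplus L^-)^*$ preserves heaviness.
- **(F2)** Tensoring with $(L'')^*$ preserves $p'$ and $|p''|$.
- **(F3)** Tensoring with $\mathfrak n$ adds one chip to $p'$ and removes one from $p''$.

Put
$$K_b(\mu)=R\operatorname{Ind}_P^G(\Bbbk[L]\otimes\mu).$$
This is a derived pushforward along $G\times^PL\to W$, so it is supported on $Z$.

In (Q) we use Bott's theorem [We, §4.1] in the following form. Given a weight $\lambda$, form the numbers $\lambda_{i,a}+\alpha_i-a$. If two of them coincide at some vertex, the derived induction of $\lambda$ from the Borel subgroup is zero. Otherwise it is a shift of the irreducible representation with these numbers as its configuration. There is no shift if $\lambda$ is dominant. With our conventions, $\mu$ corresponds to the concatenated weight $(\mu'',\mu')$.

**Lemma 4.1.** *Let $\mu$ be heavy, with $p'(\mu)\geq0$. Then $K_b(\mu)$ lies in the thick subcategory generated by the $A(\psi)$ with $\psi\in C$ and*
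$$\kappa(\psi)\leq\big(|p'(\mu)|+|p''(\mu)|,\,w(p'(\mu))\big).$$
*Moreover, if $\chi\in C$ is not parking, then $\mathcal O(\chi)$ lies in the thick subcategory generated by the $\mathcal O(\psi)$ with $\psi\in C$ and $\kappa(\psi)<\kappa(\chi)$.*

*Proof.* The Koszul resolution of $\Bbbk[L]$ gives $K_b(\mu)$ a finite filtration with pieces
$$A\otimes R\operatorname{Ind}_P^G\Big(\bigwedge\nolimits^l(W/L)^*\otimes\mu\Big)[l].$$
Adding a weight of $\bigwedge^l(W/L)^*$ to $\mu$ performs a move on $(p'(\mu),p''(\mu))$. The move is nonempty when $l>0$.

In (Q), write $\mu$ as induced from a character of the Borel subgroup, filter the exterior power by weights, and apply Bott's theorem. In both settings, the $l$-th piece is then built from shifts of objects $A(\psi)$ for which $p(\psi)$ is the result of such a move. Lemma 3.2 gives the first statement.

For the second statement, let $p'$ be the burnt part of $p(\chi)$, let $b$ be its type, and let $p''$ be the rest. Then
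$$p_i'\subseteq[0,d_i(b)),\qquad p_i''\subseteq[d_i(b),\infty).$$
Also $p'$ is parking and $w(p')=w(p(\chi))$. Let $\mu$ be the irreducible representation of $H$ with these configurations; in (T), take $\mu=\chi$.

The piece with $l=0$ is $A(\chi)$. By Lemma 3.2, all other pieces involve strictly smaller keys. Since $K_b(\mu)|_X=0$, the statement follows. ∎

**Lemma 4.2.** *For $\chi\in C$, the object $\Gamma_ZA(\chi)$ lies in the localizing subcategory generated by the $K_b(\mu)$, for all $b$ and all heavy $\mu$.*

*Proof.* Filter by strata, and then by order of pole along each stratum. This builds $\Gamma_ZA(\chi)$ from shifts of the derived pushforwards to $W$ of the bundles
$$\chi\otimes\operatorname{Sym}^n\mathcal N\otimes\det\mathcal N\qquad(n\geq0),$$
where $\mathcal N$ is the normal bundle of $Z_b$. On $L^\circ$ there is an exact sequence of $P$-equivariant bundles
$$0\to(\mathfrak g/\mathfrak p)\otimes\mathcal O\to(W/L)\otimes\mathcal O\to\mathcal N\to0.$$
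So the bundle above has a finite resolution by the bundles associated with the $P$-modules
$$\chi\otimes\bigwedge\nolimits^l(\mathfrak g/\mathfrak p)\otimes\operatorname{Sym}^{n-l}(W/L)\otimes\det(W/L)\otimes\det(\mathfrak g/\mathfrak p)^{-1}.$$

All weights of the first three factors have nonnegative double-primed coordinates. The last two factors contribute $d_i(b)-b_i$ to each double-primed coordinate at vertex $i$. Hence every composition factor is heavy. It therefore suffices to consider
$$R\operatorname{Ind}_P^G\big(R\Gamma(L^\circ,\mathcal O)\otimes\mu\big)$$
with $\mu$ heavy.

The open set $L^\circ$ is the preimage of an open subset of $L'$ under the $P$-equivariant projection $L\to L'$. The group $P$ acts on $L'$ through $H$, with weights whose double-primed coordinates are zero. Take an equivariant free resolution over $\Bbbk[L']$ and apply flat base change. This shows that $R\Gamma(L^\circ,\mathcal O)$ lies in the localizing subcategory generated by objects $\Bbbk[L]\otimes\nu$, where $\nu$ has zero double-primed weights. Tensoring with such a $\nu$ preserves heaviness. ∎

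Lemma 4.2 gives no control over $p'(\mu)$. The next step supplies that control.

### 4.3. The main step

Fix the key $\kappa$ of a parking representation, and put
$$S'=\{\chi\in C:\kappa(\chi)<\kappa\},\qquad S=\{\chi\in C:\kappa(\chi)\leq\kappa\}.$$
For each $b$, let $\Omega_b$ be the set of irreducible $H$-modules $\nu$ with
$$p'(\nu)\geq0,\qquad\big(|p'(\nu)|+|p''(\nu)|,\,w(p'(\nu))\big)<\kappa.$$
Let $\mathcal K$ consist of the objects $K_b(\nu)$, for all $b$ and all heavy $\nu\in\Omega_b$. By Lemma 4.1, $\mathcal K\subseteq\operatorname{thick}A(S')$.

**Proposition 4.3.** *For every $b$ and every heavy $\mu$, we have $K_b(\mu)\in\operatorname{Loc}(\mathcal K\cup\mathcal V_S)$.*

*Proof.* Work in the derived category of $P$-equivariant $\Bbbk[L]$-modules. For an irreducible $H$-module $\nu$, the complex
$$\operatorname{RHom}(\Bbbk[L]\otimes\nu,M)=\operatorname{RHom}_P(\nu,M)$$
is computed by Lie algebra cohomology. It has a finite filtration with pieces
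$$\operatorname{Hom}_H\Big(\nu\otimes\bigwedge\nolimits^l\mathfrak n,\,M\Big)[-l].\tag{5}$$
In particular $\Bbbk[L]\otimes\nu$ is compact. Bousfield localization [Ne] gives a triangle
$$F\to\Bbbk[L]\otimes\mu\to M$$
with the following properties. The object $F$ lies in the localizing subcategory generated by the $\Bbbk[L]\otimes\nu$ with $\nu\in\Omega_b$ heavy, and $M$ is right orthogonal to these objects.

Then $R\operatorname{Ind}_P^GF\in\operatorname{Loc}\mathcal K$. We must show that $R\operatorname{Ind}_P^GM$ vanishes on $S$. Note that
$$M\in\operatorname{Loc}\{\Bbbk[L]\otimes\nu:\nu\text{ heavy}\}.\tag{6}$$

*Step 1: $\operatorname{Hom}_H(\nu,M)$ is acyclic for every $\nu\in\Omega_b$, heavy or not.*

We use induction on $|p''(\nu)|$. If this number is negative, the claim follows from (6), (F1) and (F2).

For the inductive step, let $\Sigma\subseteq\Omega_b$ be the set of all irreducibles with given values of $p'$ and $|p''|$. Suppose first that $\nu\in\Sigma$ is heavy. By (F3) and Lemma 3.1, the constituents of $\nu\otimes\bigwedge^l\mathfrak n$ for $l>0$ lie in $\Omega_b$ and have smaller $|p''|$. So the pieces of (5) with $l>0$ are acyclic. The total complex is acyclic by the choice of $M$. Hence $\operatorname{Hom}_H(\nu,M)$ is acyclic.

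Now let $M_\Sigma$ be the sum of the $H$-isotypic components of $M$ indexed by $\Sigma$. By (F2), it is a complex of $H$-equivariant $\Bbbk[L'']$-modules. For any heavy $\nu$,
$$(\Bbbk[L]\otimes\nu)_\Sigma=\Bbbk[L'']\otimes\big(\Bbbk[L'\oplus L^-]\otimes\nu\big)_\Sigma.$$
By (F1), this is a sum of modules $\Bbbk[L'']\otimes\nu'$ with $\nu'\in\Sigma$ heavy. By (6), $M_\Sigma$ lies in the localizing subcategory generated by these modules. We have just shown that it is right orthogonal to them. So $M_\Sigma=0$, which completes the induction.

*Step 2: $\operatorname{RHom}_P(\chi,M)=0$ for $\chi\in S$.*

Let $\nu$ be an irreducible $H$-module with $\operatorname{RHom}_P(\chi,\nu)\neq0$. Then $p(\chi)=p'(\nu)\sqcup p''(\nu)$. This follows from Frobenius reciprocity and Bott's theorem in (Q), and is clear in (T). By Lemma 3.1,
$$\big(|p'(\nu)|+|p''(\nu)|,\,w(p'(\nu))\big)\leq\kappa(\chi)\leq\kappa.$$
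The left side cannot equal $\kappa$. Its word has at most $\sum_{i\geq1} b_i$ ones, while the word of $\kappa$ has $\sum_{i\geq1}\alpha_i$ ones. Hence $\nu\in\Omega_b$.

By Step 1, each cohomology module of $M$ is a union of finite-dimensional $P$-modules with no composition factor in $\Omega_b$. So $\operatorname{RHom}_P(\chi,-)$ kills each of them. Since $P$ has finite cohomological dimension, it kills $M$. Frobenius reciprocity now shows that $R\operatorname{Ind}_P^GM$ vanishes on $S$. ∎

### 4.4. Conclusion

Let $\kappa_1<\dots<\kappa_m$ be the keys of parking representations. Put
$$\mathcal B_t=\{\chi\in C:\kappa(\chi)=\kappa_t\},\qquad S_t=\{\chi\in C:\kappa(\chi)<\kappa_t\}.$$

By Lemma 4.1 and induction on the key, each $\mathcal O(\chi)$ with $\chi\in C$ is generated by parking bundles of key at most $\kappa(\chi)$. This proves hypothesis (i) of Theorem 2.2. Together with (2), it also shows that the parking bundles generate $D^b(X)$.

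For hypothesis (ii), apply §4.3 with $\kappa=\kappa_t$. Let $N\in\operatorname{Loc}A(C)$ vanish on $S_t=S'$. Lemma 4.2 and Proposition 4.3 give $\Gamma_ZN\in\operatorname{Loc}(\mathcal K\cup\mathcal V_S)$. By Lemma 2.1, $\Gamma_ZN$ vanishes on $S$, which contains $\mathcal B_{\leq t}$.

Thus $X$ has a tilting bundle in both settings. Lemma 2.3 gives Theorem B.

In the second part of Theorem A, the displayed equalities imply that $\det W$ is trivial. The existence of a simple representation makes $X\to\operatorname{Spec}R$ birational. A proper birational morphism of varieties with normal target is an isomorphism outside codimension two in the target. So Lemma 2.3 applies here too. ∎

## 5. Proof of Theorem C

If there are at most six rays, choose a line containing one of them. One side of this line contains at most two rays. If $\dim R=4$, there are exactly six weights. This proves the last sentence of the theorem.

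Use the Cox presentation. The half-plane can be taken rational. Choose integer coordinates $(\chi_1,\chi_2)$ on characters so that the half-plane is
$$|\chi|:=\chi_1+\chi_2>0,$$
and the weights in it lie on the positive coordinate axes. Inequalities between characters are understood coordinatewise. For $i=1,2$ define:

- $J_i$ is the set of weights on the $i$-th positive axis, and $n_i$ is the sum of their $i$-th coordinates;
- $I_i\supseteq J_i$ is the set of weights with positive $i$-th coordinate, and $d_i$ is the sum of their $i$-th coordinates.

Weights are counted with multiplicity. Put $I_0=J_1\cup J_2$ and $n=(n_1,n_2)$. Write $W_I$ for the subspace where the coordinates indexed by $I$ vanish. For $\theta$ with positive coordinates,
$$Z=W_{I_0}\cup W_{I_1}\cup W_{I_2}.$$
Indeed, the forms $|\chi|$, $\chi_1$ and $\chi_2$ destabilize these three subspaces. The support of any other point contains a weight in $J_1$ and one in $I_2$, or a weight in $J_2$ and one in $I_1$. The open cone on such a pair contains $\theta$. In particular, stabilizers on $W^{ss}$ are finite.

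Let $C=\{\chi\geq0\}$ and
$$\mathcal B=\{\chi\in C:\chi_1<d_1,\ \chi_2<d_2,\ \chi\not\geq n\}.$$
Divide $\mathcal B$ into blocks $\mathcal B_t=\{\chi\in\mathcal B:|\chi|=t\}$ for $t\geq0$, and put
$$S_t=\mathcal B_{<t}\cup\{\psi\in C:\psi\leq\chi\text{ for some character }\chi\geq n\text{ with }|\chi|\leq t\}.$$
We verify the hypotheses of Theorem 2.2.

**A preliminary claim.** Let $\Delta=\{\psi\in C:\psi_1<d_1,\ \psi_2<n_2\}$. Then $\mathcal O(\psi)\in\operatorname{thick}\mathcal O(\Delta)$ whenever $\psi\in C$ and $\psi_2<n_2$.

To prove this, let $Y\subseteq X$ be cut out by the coordinates in $J_1$. Its Koszul resolution gives
$$\mathcal O_Y(\psi)\in\operatorname{thick}\mathcal O(\Delta)\tag{7}$$
for $n_1\leq\psi_1<d_1$ and $0\leq\psi_2<n_2$.

On $Y$, the Koszul complexes on $J_2$ and on $I_1\setminus J_1$ are exact. When $\psi_2\geq n_2$, the first expresses $\mathcal O_Y(\psi)$ through twists with the same first coordinate and with second coordinate in $[0,\psi_2)$. When $\psi_1\geq d_1$, the second expresses it through twists with first coordinate in $[n_1,\psi_1)$ and with second coordinate at least $\psi_2$.

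By lexicographic induction, (7) holds for all $\psi\geq(n_1,0)$. The claim follows by induction on $\psi_1$, using the Koszul resolution of $\mathcal O_Y(\psi)$ again.

**Hypothesis (i).** Let $0\leq\psi\leq\chi$, where $\chi\geq n$ and $|\chi|\leq t$. If $\psi\geq n$, the Koszul complex on $I_0$ expresses $\mathcal O(\psi)$ through coordinatewise smaller elements of $C$. By induction and symmetry, we may assume $\psi_2<n_2$.

If $\psi_1<d_1$, then $\psi\in\mathcal B_{<t}$. Otherwise $t\geq d_1+n_2$, so $\Delta\subseteq\mathcal B_{<t}$ and the claim applies. This proves (i). Letting $t$ grow and using (2) shows that $\mathcal O(\mathcal B)$ generates.

**Hypothesis (ii).** Let $N\in\operatorname{Loc}A(C)$ vanish on $S_t$. Let $\check C_J$ be the Čech complex computing $R\Gamma(W\setminus W_J,\mathcal O)$. Since $W_{I_1}\cap W_{I_2}\subseteq W_{I_0}$, there is a triangle
$$\Gamma_{W_{I_0}}N\to\Gamma_ZN\to\Gamma_{W_{I_1}}(N\otimes\check C_{J_2})\oplus\Gamma_{W_{I_2}}(N\otimes\check C_{J_1}).$$

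Consider the first summand on the right with $A(\chi)$ in place of $N$, for $\chi\in C$. Its cohomology involves only Laurent monomials with negative exponents on $I_1$ and nonnegative exponents outside $I_1\cup J_2$. Every character $\psi$ that occurs therefore has $\psi_1\geq\chi_1+d_1$. So this summand vanishes on $\mathcal B$, and the same holds for $N$. The second summand is symmetric.

The object $\Gamma_{W_{I_0}}N$ lies in the localizing subcategory generated by the modules $\Bbbk[W_{I_0}]\otimes\mu$ with $\mu\geq n$. If $|\mu|\leq t$, the Koszul resolution places this module in $\operatorname{thick}A(S_t)$. If $|\mu|>t$, the module vanishes on
$$S=\{\psi\in C:|\psi|\leq t\},$$
because every weight $\beta\notin I_0$ has $|\beta|\leq0$. By Lemma 2.1, $\Gamma_{W_{I_0}}N$ vanishes on $S$. This proves (ii).

Theorem 2.2 and Lemma 2.3 finish the proof. ∎

## 6. Toric quiver varieties and Hibi rings

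**Proof of Corollary D.** (1) An affine toric quiver variety is defined by the semigroup of nonnegative integer circulations on a quiver. The following operations do not change this semigroup:

- deleting an arrow that lies on no oriented cycle;
- joining two connected components at a vertex;
- contracting a non-loop arrow whose nonnegativity follows from that of the other arrows.

After these operations, the quiver is connected and its arrows correspond to the facets of the cone. The coordinate of each arrow is a primitive linear form, since it takes the value $1$ on an oriented cycle. The class group is therefore the image of the incidence map, and an arrow $j\to i$ has weight $\epsilon_i-\epsilon_j$. Theorem B applies.

(2) Let $(V,E)$ be a connected Hasse diagram. Consider the semigroup of order-preserving functions $V\to\mathbb Z$, modulo constants. For $\widehat\Pi$, its ring is the Hibi ring. The rings of balanced signed posets also have this form, up to Laurent variables [Ma, §5].

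The facets correspond to the edges, and the class group is $\mathbb Z^E/\delta\mathbb Z^V$, where $\delta$ is the coboundary. Embed the graph in the sphere, with set of faces $F$. The next coboundary identifies the class group with the sum-zero lattice in $\mathbb Z^F$. The weight of an edge is its left face minus its right face. Theorem B applies.

(3) The rank of the class group is the cycle rank of the graph. By Kuratowski's theorem, a graph of cycle rank at most three is planar. ∎

**Proof of Proposition E.** We first consider a unimodular analogue of the example in [SV1, §10.1]. Take the quiver with vertex set $\mathbb Z/3$, with three arrows $i\to i+1$ and one arrow $i+1\to i$ for each $i$. Let $R$ be its ring of circulations. This is a Cox presentation, with
$$\operatorname{Cl}(R)=\{\chi\in\mathbb Z^3:\chi_0+\chi_1+\chi_2=0\}.$$

Write $M_\chi=A(\chi)^G$. Suppose that $\Lambda=\operatorname{End}_R(\bigoplus_{\chi\in S}M_\chi)$ is an NCCR, for a set $S$ of distinct classes. We show that $\#S\leq12$ and that $\#S=13$.

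*The upper bound.* Invert the monomial of a 2-cycle that avoids vertex $i$. Up to polynomial and Laurent variables, $M_\chi$ becomes the degree $\chi_i$ part of a polynomial ring with four variables of degree $1$ and four of degree $-1$. By the Künneth formula for Segre products [GW], this module is Cohen–Macaulay only if $|\chi_i|\leq3$.

Hence any two elements of $S$ differ by at most $3$ in each coordinate. So $\#S$ is at most the largest coefficient of $(1+z+z^2+z^3)^3$, which is $12$.

*The exact count.* Let $X$ be as in setting (T); here it is a smooth toric variety. By Lemma 4.2, each character $\psi$ in the cohomology of $\Gamma_ZA$ satisfies $\psi_1\geq4$, $\psi_2\geq4$ or $\psi_1+\psi_2\geq4$. Thus (1) gives $\operatorname{RHom}(\mathcal O(S),\mathcal O(S))=\Lambda$.

Since $\Lambda$ has finite global dimension, $\operatorname{thick}\mathcal O(S)$ is a component of a semiorthogonal decomposition of $D^b(X)$. By (4), this decomposition is orthogonal. As $X$ is connected, $\mathcal O(S)$ generates $D^b(X)$.

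The algebra $\Lambda$ is nonnegatively graded, with degree zero part $\Bbbk^S$, and has finite global dimension. Therefore $K_0(X)\cong K_0(\Lambda)\cong\mathbb Z^S$. On the other hand, the Białynicki-Birula decomposition shows that the rank of $K_0(X)$ is the number of torus-fixed points. These correspond to spanning trees directed away from $0$, and there are $9+3+1=13$ of them.

This contradiction shows that $R$ has no splitting NCCR.

*The Hibi ring.* Let $\Pi$ be the ten-element poset whose maximal chains are
$$c_i<x_i<y_i<v,\qquad c_i<u<x_3<y_3\qquad(i=1,2).$$
These chains have equal length, so $\Bbbk[\Pi]$ is Gorenstein [Hi]. The Hasse diagram of $\widehat\Pi$ has $12$ vertices and $14$ edges, so the class group is $\mathbb Z^3$.

Deleting $\hat0$ leaves three internally disjoint paths from $u$ to $v$:
$$u\leftarrow c_i\to x_i\to y_i\to v\quad(i=1,2),\qquad u\to x_3\to y_3\to\hat1\leftarrow v.$$
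Each has three forward edges and one backward edge. Up to a constant, an order-preserving function on this graph is an assignment of nonnegative increments with the same signed sum along all three paths. This is exactly a nonnegative circulation on the quiver above.

Consequently, inverting the monomial given by the indicator function of $\widehat\Pi\setminus\{\hat0\}$ turns $\Bbbk[\Pi]$ into $R[t^{\pm1}]$. A splitting NCCR of $\Bbbk[\Pi]$ would localize to one of $R[t^{\pm1}]$. Since $\operatorname{Cl}(R[t^{\pm1}])=\operatorname{Cl}(R)$, that would be the Laurent extension of a splitting NCCR of $R$, which does not exist. ∎
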